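\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\I}{\mathcal I}
\newcommand{\RP}{\mathbf{RP}}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fp}{\mathfrak p}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Avg}{Avg}

\begin{document}

\title{Enveloping semigroups without free subsemigroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

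\begin{abstract}
We prove an alternative for an arbitrary homeomorphism of a compact metric space. Either its enveloping semigroup contains a free subsemigroup of rank two, or there is an integer $d$ such that every ergodic measure is supported on a minimal set and every minimal set is a uniquely ergodic, almost one-to-one and measure-theoretically isomorphic extension of an inverse limit of $d$-step nilsystems. In particular, every nontrivial semigroup identity forces this structure, and we find the optimal $d$ for each identity. We deduce a higher order version of the Eberlein decomposition. The method also characterizes the ergodic systems of order $d$ by the centralizers of their self-joinings.
\end{abstract}

\maketitle

\section{Introduction}

Let $T$ be a homeomorphism of a compact metric space $X$. The enveloping semigroup $E(X)$ of the system $(X,T)$ is the pointwise closure of the powers of $T$. A basic problem, going back to Ellis, is to understand how much of the dynamics is determined by the multiplication in $E(X)$. The two classical answers are that $E(X)$ is a group exactly when the system is distal, and that a minimal system has a commutative enveloping semigroup exactly when it is a group rotation \cite{Aus}.

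Since the work of Host and Kra \cite{HK05} and of Host, Kra and Maass \cite{HKM}, rotations are viewed as the first level of a hierarchy. Its $d$-th level consists of the {\it systems of order $d$}, the minimal inverse limits of $d$-step nilsystems. Glasner \cite{Gl93} was the first to relate the second level to nilpotency of $E(X)$. Donoso \cite{Don} showed that the enveloping semigroup of a system of order $d$ is a $d$-step topologically nilpotent group, meaning that its series of closed commutator subgroups stops after $d$ steps. He proved the converse for $d=2$, and Qiu and Zhao \cite{QZ} proved it for all $d$. \'Alvarez and Donoso \cite{AD} described the proximal extensions of these systems by means of the $\tau$-topology.

In these results the system is minimal, and the hypothesis is modelled on nilpotent groups. We show that neither restriction is needed for nilsystems to appear. It is enough that any two elements of $E(X)$ satisfy some relation.

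\begin{thm}\label{thm:main}
Let $(X,T)$ be a topological dynamical system. Either $E(X)$ contains a free subsemigroup of rank two, or there is an integer $d\geq1$ for which the following hold.
\begin{enumerate}
\item The support of every ergodic invariant measure is a minimal set.
\item Every minimal set $M\subseteq X$ is uniquely ergodic. The map from $M$ onto its maximal factor of order $d$ is almost one-to-one and is an isomorphism of measure preserving systems.
\end{enumerate}
\end{thm}

The second case holds, for instance, if the two-generated subsemigroups of $E(X)$ have subexponential growth. Its conclusion is a higher order counterpart of the structure theorem for minimal tame systems of Huang \cite{Hu}, Kerr and Li \cite{KL} and Glasner \cite{Gl07}, where the assumption is on the topology of $E(X)$. For minimal systems, almost one-to-one extensions of inverse limits of nilsystems were previously obtained from the absence of combinatorial independence \cite{DDMSY,Qiu}.

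An {\it identity} is a formal equality $u=v$ between two distinct nonempty words. A semigroup satisfies it if the two words take the same value under every substitution of the letters. Such a semigroup has no free subsemigroup of rank two, and in this situation we can determine the integer $d$.

\begin{thm}\label{thm:step}
Let $(X,T)$ be a topological dynamical system and let $d\geq 1$.
\begin{enumerate}
\item If $(X,T)$ is of order $d+1$ but not of order $d$, then $E(X)$ contains free $(d+1)$-step nilpotent groups of every finite rank.
\item If $E(X)$ satisfies an identity that fails in some $(d+1)$-step nilpotent group, then conclusions (1) and (2) of Theorem \ref{thm:main} hold with this value of $d$.
\end{enumerate}
\end{thm}

Every identity fails in some nilpotent group, since free groups are residually nilpotent. The bound is optimal for each identity: if it holds in all $(d+1)$-step nilpotent groups, then by \cite{Don} it holds in the enveloping semigroup of every system of order $d+1$.

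For distal systems we obtain an analogue of Rosenblatt's alternative for solvable groups \cite{Ros}.

\begin{cor}\label{cor:distal}
The enveloping semigroup of a distal system either contains a free subsemigroup of rank two or is a nilpotent group. It is $d$-step nilpotent if and only if every minimal subset is a system of order $d$.
\end{cor}

As a special case, the word ``topologically'' can be removed from the theorem of Qiu and Zhao, as was asked in \cite{Don} and \cite{QZ}.

\medskip

Some identities give more. Put $u_0=x$, $v_0=y$, and
$$u_{k+1}=u_kz_{k+1}v_k,\qquad v_{k+1}=v_kz_{k+1}u_k .$$
Mal'cev \cite{Mal} and Neumann and Taylor \cite{NT} showed that a group is $d$-step nilpotent if and only if it satisfies $u_d=v_d$. This identity serves as a definition of nilpotency for semigroups. Its two sides begin with different letters and end with different letters.

\begin{thm}\label{thm:eberlein}
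Suppose that $E(X)$ satisfies an identity whose sides have different first letters and different last letters, and which fails in some $(d+1)$-step nilpotent group, where $d\geq1$. Then every orbit closure in $X$ is uniquely ergodic, and its unique minimal subset is a system of order $d$. Moreover, for every $x\in X$ there is a point $y$ in this minimal subset such that
$$\lim_{N\to\infty}\ \sup_{m\in\Z}\ \frac1N\sum_{n=m+1}^{m+N}\dist(T^nx,T^ny)=0.$$
\end{thm}

Thus, for $f\in C(X)$, the sequence $f(T^nx)$ is the sum of a $d$-step nilsequence and a sequence tending to zero in uniform density. For the identity $xy=yx$ this is Eberlein's decomposition of a weakly almost periodic sequence (see \cite{Eb,EN}).

Our last result is a purely measure-theoretic counterpart of the theorem of Donoso, Qiu and Zhao. Self-joinings may have countably many coordinates.

\begin{thm}\label{thm:centralizer}
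An ergodic measure preserving system is isomorphic to a system of order $d$ if and only if the centralizer of each of its ergodic self-joinings is $d$-step nilpotent.
\end{thm}

The proof of Theorem \ref{thm:main} starts from the fact that a random arithmetic progression $(x_j)$ in an ergodic system is almost surely shifted by an element $p$ of $E(X)$, in the sense that $px_j=x_{j+1}$. If the system is not of the stated form, we find a second element $q$ that agrees with $p$ except at one place, where it jumps to a parallel progression. Applying a word in $p$ and $q$ to a suitable point then reveals any chosen letter of the word.

Random progressions go back to Furstenberg \cite{Fur}; see also \cite{Fra}. We pass from measure to topology through a continuity lemma in the spirit of the continuity of dual functions in \cite{HKM}. The almost one-to-one property is obtained by adapting Glasner's proof that minimal proximal flows are weakly mixing \cite{Gl76}.

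\section{Preliminaries}

\subsection{Systems and extensions}
A {\it system} $(X,T)$ is a compact metric space with a homeomorphism. We write $T$ for the transformation in every system, and we let it act diagonally on products. Invariant measures are Borel probability measures, and functions are real valued.

For a factor map $\pi\colon X\to Y$ of minimal systems, put $R_\pi=\{(x,x'):\pi x=\pi x'\}$. The map $\pi$ is {\it proximal} if the orbit closure of each pair in $R_\pi$ meets the diagonal. It is {\it almost one-to-one} if some fiber is a singleton. In that case the points with singleton fibers form a dense $G_\delta$ set and $\pi$ is proximal.

For any $\pi$, the continuity points of the upper semicontinuous map $y\mapsto\pi^{-1}(y)$ form an invariant dense $G_\delta$ set $Y_0\subseteq Y$. If $\pi x\in Y_0$, then $\pi$ maps neighborhoods of $x$ to neighborhoods of $\pi x$.

\begin{thm}[\cite{Gl75}, Section 3]\label{thm:rim}
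Let $\pi\colon X\to Y$ be a factor map between minimal distal actions of a group. There is a weak$^*$ continuous equivariant map $y\mapsto\kappa_y$, where $\kappa_y$ is a probability measure on $\pi^{-1}(y)$.
\end{thm}

\subsection{The enveloping semigroup}
The semigroup $E(X)$ is the closure of $\{T^n:n\in\Z\}$ in $X^X$. It acts diagonally on $X^I$ for every set $I$, and the orbit closure of $\xi\in X^I$ is $E(X)\xi$. We will always produce elements of $E(X)$ in this way.

We use the following facts about minimal left ideals \cite[Chapter 6]{Aus}. A minimal left ideal $\mathcal M$ is closed, and it is the union of the groups $e\mathcal M$, where $e$ ranges over its idempotents. For each such $e$ we have $pe=p$ for all $p\in\mathcal M$, and any other minimal left ideal contains an idempotent $e'$ with $ee'=e'$ and $e'e=e$.

\begin{lem}\label{lem:free}
Let $p,q$ be elements of a semigroup. Suppose that distinct words in $p,q$ of the same length $L\geq2$ always have distinct values. Then $p,q$ generate a free subsemigroup of rank two.
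\end{lem}

\begin{proof}
Suppose that distinct words $u,v$ have the same value, with $|u|\leq|v|$. For each letter $t$, the words $utv$ and $vtu$ have the same length and the same value, so they are identical. If $|u|=|v|$, this gives $u=v$. Otherwise the letter of $v$ in position $|u|+1$ equals $t$ for both choices of $t$. Both cases are impossible.
\end{proof}

\subsection{Nilsystems and systems of order $d$}
The lower central series of a group $G$ is $G_1=G$, $G_{k+1}=[G_k,G]$, and $G$ is $d$-step nilpotent if $G_{d+1}$ is trivial. A {\it $d$-step nilsystem} is a translation $g\Gamma\mapsto\tau g\Gamma$ of $G/\Gamma$, where $G$ is a $d$-step nilpotent Lie group and $\Gamma$ is discrete and cocompact. If $G$ is connected and simply connected, the rational span of $\log\Gamma$ defines a rational structure on its Lie algebra.

\begin{thm}[\cite{Par}, \cite{Lei2}; see also \cite{HK18}]\label{thm:nil}\leavevmode
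\begin{enumerate}
\item An action of $\Z^r$ by translations of a nilmanifold is distal. Each orbit closure is a subnilmanifold on which the action is minimal and uniquely ergodic.
\item Let $H$ be a connected, simply connected nilpotent Lie group with Lie algebra $\fh$ and lattice $\Delta$. Let $b\in H$, let $\alpha$ be a unipotent automorphism preserving $\Delta$, and let $D=\log\alpha$, acting on $\fh$. The map $h\Delta\mapsto b\alpha(h)\Delta$ is minimal if and only if $\ell(\log b)$ is irrational for every nonzero rational linear form $\ell$ on $\fh$ that vanishes on $[\fh,\fh]+D\fh$.
\end{enumerate}
\end{thm}

By (1), a system $Y$ of order $d$ is distal and has a unique invariant measure, which we denote by $m_Y$. Also, every orbit closure in a countable product of systems of order $d$ is of order $d$.

\begin{thm}[\cite{HKM}, \cite{SY}]\label{thm:rp}
A minimal system $X$ has a maximal factor of order $d$, namely $Z_d(X)=X/\RP^{[d]}(X)$, where $\RP^{[d]}(X)$ is the regionally proximal relation of order $d$. A factor map $X\to Y$ sends $\RP^{[d]}(X)$ onto $\RP^{[d]}(Y)$. In particular, factors and inverse limits of systems of order $d$ are of order $d$.
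\end{thm}

\begin{thm}[\cite{Don}]\label{thm:donoso}
The enveloping semigroup of a system of order $d$ is a $d$-step nilpotent group.
\end{thm}

\subsection{Host--Kra factors and multiple averages}
Let $\nu$ be an ergodic measure on a system $(W,T)$. Put $\nu^{[0]}=\nu$, and let $\nu^{[s+1]}$ be the relatively independent square of $\nu^{[s]}$ over its invariant $\sigma$-algebra. For a bounded function $f$, let $f^{[s]}$ be the tensor product of $2^s$ copies of $f$. The Host--Kra seminorms are given by $\nn f_s^{2^s}=\int f^{[s]}\,d\nu^{[s]}$. They do not change when $f$ is lifted to an ergodic extension.

\begin{thm}[\cite{HK05}; see also the appendix of \cite{HKM}]\label{thm:hk}\leavevmode
\begin{enumerate}
\item For $d\geq1$ there is a measurable factor map from $(W,\nu)$ onto a system $Z_d(\nu)$ of order $d$, such that $\E(f|Z_d(\nu))=0$ if and only if $\nn f_{d+1}=0$.
\item If $\nu^{[s]}=\int\rho_\theta\,d\theta$ is the ergodic decomposition, then $\nu^{[s+l]}=\int\rho_\theta^{[l]}\,d\theta$.
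\item If $f_1,\dots,f_l$ are bounded and $\nn{f_j}_l=0$ for some $j$, then $\frac1N\sum_{n=1}^N\prod_{j=1}^lT^{jn}f_j$ tends to $0$ in $L^2(\nu)$.
\item The measure-theoretic centralizer of a system of order $d$ is $d$-step nilpotent.
\end{enumerate}
\end{thm}

\begin{thm}[\cite{Lei1}]\label{thm:leibman}
Let $a_1,\dots,a_l\in\Z^r$ be distinct and nonzero. For bounded $f_1,\dots,f_l$, the averages of $\prod_iT^{a_i\cdot n}f_i$ converge in $L^2(\nu)$ along every F\o lner sequence in $\Z^r$. There is an integer $s$ such that the limit is zero whenever $\E(f_i|Z_s(\nu))=0$ for some $i$.
\end{thm}

If the averages of a bounded function $c$ on $\Z^r$ converge along every F\o lner sequence, then the limit does not depend on the sequence, and we denote it by $\Avg c$. It can be computed by averaging first in some of the variables and then in the others, provided the inner limits exist. To see this, use boxes whose sides in the inner variables grow fast enough.

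\section{Random progressions}\label{sec:prog}

Throughout this section $(W,T)$ is a system and $\nu$ is an ergodic measure. Let $A$ be the free abelian group with basis $e_0,e_1,\dots$. For $a=\sum a_ie_i$ and an integer vector $n=(n_0,n_1,\dots)$, write $a\cdot n=\sum a_in_i$. On $\Omega=W^A$ we have the diagonal action of $T$ and the shifts $(\sigma_b\omega)_a=\omega_{a+b}$.

A {\it product over} a finite set $J\subseteq A$ is a function $F(\omega)=\prod_{a\in J}f_a(\omega_a)$, where the $f_a$ are bounded Borel functions. Its correlation
$$c_F(n)=\int\prod_{a\in J}f_a(T^{a\cdot n}w)\,d\nu(w)$$
depends on finitely many of the $n_i$. By Theorem \ref{thm:leibman}, the formula
\begin{equation}\label{eq:Lambda}
\int F\,d\Lambda=\Avg c_F
\end{equation}
for continuous $f_a$ defines a probability measure $\Lambda$ on $\Omega$. Each coordinate has law $\nu$, so \eqref{eq:Lambda} extends to all products by approximation in $L^1(\nu)$. The measure $\Lambda$ is invariant under $T$ and under the shifts. We write $\I$ for the $\sigma$-algebra of $T$-invariant sets in $\Omega$.

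\begin{lem}\label{lem:shift}
Let $F,G$ be products, and let $e_i$ be a basis vector that does not occur in their indices. Then
\begin{equation}\label{eq:inv}
\int\E(F|\I)\,G\,d\Lambda=\int(F\circ\sigma_{e_i})\,G\,d\Lambda=\Avg(c_Fc_G).
\end{equation}
Consequently $\E(F\circ\sigma_b|\I)=\E(F|\I)$ for every $b\in A$, and every $\I$-measurable function is almost everywhere invariant under the shifts.
\end{lem}

\begin{proof}
Compute the middle integral by \eqref{eq:Lambda}. Averaging first in $n_i$ gives $c_Fc_G$, because $\nu$ is ergodic. Averaging first in the other variables gives $\int(F\circ T^{n_i})G\,d\Lambda$, whose average in $n_i$ is the integral on the left. This proves \eqref{eq:inv}.

Since $c_{F\circ\sigma_b}=c_F$, expanding the square by \eqref{eq:inv} gives $\|\E(F\circ\sigma_b|\I)-\E(F|\I)\|_2=0$. Finally, $\E(F\circ\sigma_b|\I)=\E(F|\I)\circ\sigma_b$, and the functions $\E(F|\I)$ span a dense subspace of $L^2(\I)$.
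\end{proof}

Part (1) of the next lemma is a reformulation of an estimate in \cite{BHK}. In part (2), it is essential that the factor does not depend on the number of blocks.

\begin{lem}\label{lem:seminorm}
Let $F=\prod_{a\in J}f_a(\omega_a)$. Then $\E(F|\I)=0$ in each of the following cases.
\begin{enumerate}
\item $J=\{je_0:0\leq j\leq d\}$ with $d\geq1$, and $\E(f_a|Z_d(\nu))=0$ for some $a\in J$.
\item $J=J_1\cup\dots\cup J_K$, where $J_k=\{e_k+je_0:0\leq j<L_k\}$ and $L_k\geq2$, and $\E(f_a|Z_{L_k}(\nu))=0$ for some $k$ and some $a\in J_k$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $s,l\geq1$ and let $h_0,\dots,h_l$ be bounded functions with $\nn{h_i}_{s+l}=0$ for some $i$. We first show that
\begin{equation}\label{eq:semi}
\frac1N\sum_{n=1}^N\nn{h_0\cdot T^nh_1\cdots T^{ln}h_l}_s^{2^s}\longrightarrow0.
\end{equation}
The $n$-th term is $\int\prod_jT^{jn}h_j^{[s]}\,d\nu^{[s]}$. By Theorem \ref{thm:hk}(2), the $l$-th seminorm of $h_i^{[s]}$ vanishes in almost every ergodic component of $\nu^{[s]}$. If $i\geq1$, apply Theorem \ref{thm:hk}(3) in each component and integrate. If $i=0$, first compose the integrand with $T^{-ln}$ and use $T^{-1}$ in place of $T$.

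By \eqref{eq:inv} we have $\|\E(F|\I)\|_2^2=\Avg c_F^2$. Since $\nn h_1=|\int h\,d\nu|$, part (1) is \eqref{eq:semi} with $s=1$ and $l=d$.

For (2), assume that all $|f_a|\leq1$, and put $g_{n_0}=\prod_{j<L_k}T^{jn_0}f_{e_k+je_0}$. Then $c_F(n)=\int T^{n_k}g_{n_0}\cdot h\,d\nu$, where $|h|\leq1$ and $h$ does not depend on $n_k$. The average of $c_F^2$ in $n_k$ is the inner product of $h\otimes h$ with the projection of $g_{n_0}\otimes g_{n_0}$ onto the invariant functions in $L^2(\nu\times\nu)$. This projection has norm $\nn{g_{n_0}}_2^2$. Now average in the other variables, and apply the Cauchy--Schwarz inequality and \eqref{eq:semi} with $s=2$ and $l=L_k-1$.
\end{proof}

The following lemma allows us to obtain topological information from $\Lambda$.

\begin{lem}\label{lem:cont}
Let $\psi\colon(W,\nu)\to(Y,m_Y)$ be a measurable factor map onto a system of finite order. Let $a\in A$, let $H$ be a product over a set not containing $a$, and let $G$ be bounded and $\I$-measurable. Then there is a continuous function $\Phi$ on $Y$ such that
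$$\int G(\omega)H(\omega)\,g(\psi\omega_a)\,d\Lambda(\omega)=\int\Phi g\,dm_Y\qquad\text{for all }g\in L^\infty(m_Y).$$
\end{lem}

\begin{proof}
After a shift we may take $a=0$. The formula defines an element $\Phi(G,H)$ of $L^\infty(m_Y)$. We must show that it belongs to $C(Y)$, which is a closed subspace since $m_Y$ has full support.

We first remove $G$. The function $\E(|G|\,|\,\omega_0)$ is $T$-invariant, hence constant. Therefore $\|\Phi(G,H)\|_\infty\leq\|G\|_1\|H\|_\infty$, and it suffices to treat $G=\E(F|\I)$ for a product $F$. By \eqref{eq:inv}, we then have $\Phi(G,H)=\Phi(1,(F\circ\sigma_{e_i})H)$ for large $i$, and the new product does not involve $\omega_0$. So we assume that $G=1$ and $H=\prod_{b\in J}f_b(\omega_b)$, with $0\notin J$ and $|f_b|\leq1$.

By Theorem \ref{thm:leibman}, for a suitable $s$ we may replace every $f_b$ by $\E(f_b|Z_s(\nu))$. The image of $\nu$ in $Z_s(\nu)\times Y$ is ergodic. Its support is thus an orbit closure, and hence a system of finite order. Replacing $W$ by this support, we may assume that $W$ is a system of finite order and that $\psi$ is continuous.

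Let $b\in J$, and let $t$ be the greatest common divisor of its entries. By \eqref{eq:Lambda} and the mean ergodic theorem, $\E(f(\omega_b)|\omega_0)$ is the conditional expectation of $f$ on the $T^t$-invariant sets, evaluated at $\omega_0$. These sets form a finite algebra whose atoms have measure at least $1/t$, so this function is bounded by $t\|f\|_1$. Hence a small change of $f_b$ in $L^1(\nu)$ causes a uniformly small change of $\Phi$, and we may assume that all the $f_b$ are continuous.

Suppose that $J$ lies in the span of $e_0,\dots,e_{r-1}$. Let $(m,n)\in\Z\times\Z^r$ act on $W^{J\cup\{0\}}$ by $T^{m+b\cdot n}$ in the coordinate $b$. Let $N$ be the orbit closure of a diagonal point; it contains the whole diagonal. By Theorem \ref{thm:nil}(1) and passage to inverse limits, $N$ is minimal, distal and uniquely ergodic. By \eqref{eq:Lambda}, its invariant measure is the marginal of $\Lambda$ on $W^{J\cup\{0\}}$.

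The map $\omega\mapsto\psi\omega_0$ is a factor map from $N$ to $Y$, where $(m,n)$ acts on $Y$ by $T^m$. Let $\kappa_y$ be given by Theorem \ref{thm:rim}. The measure $\int\kappa_y\,dm_Y(y)$ is invariant, so it equals the marginal of $\Lambda$. Thus $\Phi(y)=\int H\,d\kappa_y$, which is continuous.
\end{proof}

\begin{cor}\label{cor:closure}
In the setting of Lemma \ref{lem:cont}, let $G,H,g\geq0$, and let $C$ be the support of the measure $g\,m_Y$. If $\int GH\,g(\psi\omega_a)\,d\Lambda=0$, then $\int GH\,1_C(\psi\omega_a)\,d\Lambda=0$.
\end{cor}

\begin{proof}
The function $\Phi$ is continuous and nonnegative, and its integral with respect to $g\,m_Y$ is zero. Hence it vanishes on $C$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

Let $\mu$ be an ergodic measure on $X$, let $d\geq1$, and let $\phi\colon X\to Z_d(\mu)$ be the measurable factor map. Denote by $\widehat\mu$ the image of $\mu$ under $x\mapsto(x,\phi x)$, and by $\widehat X\subseteq X\times Z_d(\mu)$ its support.

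\begin{de}
A {\it $d$-defect} of $\mu$ is an ergodic measure $\lambda$ on $X\times X$ with first marginal $\mu$ such that
$$x'\neq x\quad\text{and}\quad(x',\phi x)\in\widehat X\qquad\text{for $\lambda$-almost every }(x,x').$$
\end{de}

The second marginal of $\lambda$ need not be $\mu$. This is why defects also detect the failure of minimality and of unique ergodicity.

Assume that $E(X)$ has no free subsemigroup of rank two. The proof has three steps.

\medskip

{\bf Step 1: For some $d$, no ergodic measure has a $d$-defect.}

Suppose the contrary. Let $(L_k,j_k)_{k\geq1}$ enumerate the pairs of integers $(L,j)$ with $L\geq2$ and $0\leq j<L$. For each $k$, choose an ergodic measure $\mu_k$ with an $L_k$-defect $\lambda_k$. Write $\phi_k\colon X\to Y_k=Z_{L_k}(\mu_k)$ for the factor map. Let $W=(X\times X)^\N$, and let $\nu$ be an ergodic joining of the $\lambda_k$, for instance a typical ergodic component of their product. We apply Section \ref{sec:prog} to $(W,\nu)$.

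For $\omega\in\Omega$, let $(x_{k,j},x'_{k,j})\in X\times X$ be the $k$-th entry of $\omega_{e_k+je_0}$. This pair has law $\lambda_k$. Let $\xi(\omega)$ be the point of a countable power of $X$ whose entries are
$$x_{k,j}\quad(k\geq1,\ 0\leq j<L_k)\qquad\text{and}\qquad x'_{k,j}\quad(k\geq1,\ j_k<j<L_k).$$
Let $\xi^*(\omega)$ be obtained from $\xi(\omega)$ by replacing the entry $x_{k,j_k}$ with $x'_{k,j_k}$, for every $k$. Both $\xi$ and $\xi^*$ are continuous and commute with $T$.

Let $\Lambda_\omega$ be the ergodic component of $\Lambda$ at $\omega$ for the transformation $T$, and let $S(\omega)$ be the support of its image under $\xi$. Almost every $\omega$ is generic for $\Lambda_\omega$. Together with Lemma \ref{lem:shift}, this gives
\begin{equation}\label{eq:S}
S(\sigma_{e_0}\omega)=S(\omega)\subseteq E(X)\,\xi(\omega)\qquad\text{for almost every }\omega.
\end{equation}

\medskip

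{\it Claim 1: Almost surely, both $\xi(\omega)$ and $\xi^*(\omega)$ belong to $S(\omega)$.}

Let $U$ be an open box restricting finitely many entries, and put $B=\{\omega:\Lambda_\omega(\xi^{-1}U)=0\}$. Then $B\in\I$ and
\begin{equation}\label{eq:B}
\int1_B\cdot1_U\circ\xi\,d\Lambda=0.
\end{equation}
Since there is a countable base of such boxes, this proves the claim for $\xi$, and it suffices to prove \eqref{eq:B} with $\xi^*$ in place of $\xi$.

Only finitely many of the replacements affect $1_U$, and we perform them one at a time. Just before the $k$-th replacement, the equality that we know has the form
$$\int1_B\,H\,1_V(x_{k,j_k})\,d\Lambda=0.$$
Here $V\subseteq X$ is open, and $H\geq0$ is a product over $J\setminus\{e_k+j_ke_0\}$, with $J$ as in Lemma \ref{lem:seminorm}(2).

Let $g=\E_{\mu_k}(1_V|Y_k)$. The function $1_V-g\circ\phi_k$ has vanishing $(L_k+1)$-th seminorm, and so does its lift to $W$. Lemma \ref{lem:seminorm}(2) therefore gives
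$$\int1_B\,H\,g(\phi_kx_{k,j_k})\,d\Lambda=0.$$
By Corollary \ref{cor:closure}, we may replace $g$ here by the indicator of $C=\supp(g\,m_{Y_k})$.

If $x'\in V$ and $(x',y)\in\supp\widehat{\mu_k}$, then $\int_Og\,dm_{Y_k}=\widehat{\mu_k}(V\times O)>0$ for every open set $O$ containing $y$, and so $y\in C$. Since $\lambda_k$ is a defect, it follows that $1_V(x'_{k,j_k})\leq1_C(\phi_kx_{k,j_k})$ almost surely. Hence $\int1_B\,H\,1_V(x'_{k,j_k})\,d\Lambda=0$. This completes the replacement and proves the claim.

\medskip

Choose $\omega$ such that \eqref{eq:S} holds, Claim 1 holds at $\sigma_{e_0}\omega$, and $x_{k,L_k}\neq x'_{k,L_k}$ for all $k$. There are $p,q\in E(X)$ with
$$p\,\xi(\omega)=\xi(\sigma_{e_0}\omega),\qquad q\,\xi(\omega)=\xi^*(\sigma_{e_0}\omega).$$
On the entries of $\xi(\omega)$, both elements act by $x_{k,j}\mapsto x_{k,j+1}$ and $x'_{k,j}\mapsto x'_{k,j+1}$, except that
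$$q\,x_{k,j_k}=x'_{k,j_k+1}.$$
Let $w=w_{L_k-1}\cdots w_1w_0$ be a word of length $L_k$ in $p,q$. Then $wx_{k,0}$ equals $x_{k,L_k}$ if $w_{j_k}=p$, and equals $x'_{k,L_k}$ if $w_{j_k}=q$. As $(L_k,j_k)$ runs over all pairs, distinct words of the same length $L\geq2$ have distinct values. By Lemma \ref{lem:free}, this contradicts our assumption.

\medskip

{\bf Step 2: Minimality and unique ergodicity.}

Fix $d$ as in Step 1 and an ergodic measure $\mu$. Let $\widehat R\subseteq\widehat X\times\widehat X$ be the set of pairs with the same projection to $Z_d(\mu)$. An invariant measure on $\widehat R$ with first marginal $\widehat\mu$ is carried by the diagonal, since otherwise one of its ergodic components would project to a $d$-defect of $\mu$.

Let $\mu'$ be any invariant measure on $\widehat X$. As $Z_d(\mu)$ is uniquely ergodic, we can form the relatively independent joining of $\widehat\mu$ and $\mu'$ over $Z_d(\mu)$. It is carried by the diagonal, so $\mu'=\widehat\mu$. Thus $\widehat X$ has only one invariant measure. This measure has full support, so $\widehat X$ is minimal. It also follows that every invariant measure on $\widehat R$ is carried by the diagonal.

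The set $M=\supp\mu$ is a factor of $\widehat X$, so it is minimal and uniquely ergodic. Every minimal subset of $X$ is the support of an ergodic measure, and hence arises in this way.

Let $\pi\colon M\to Y=Z_d(M)$ be the factor map. By Theorem \ref{thm:rp}, the set $\RP^{[d]}(\widehat X)$ is contained in $\widehat R$ and maps onto $R_\pi$. Invariant measures lift through factor maps, so every invariant measure on $R_\pi$ is carried by the diagonal. Applied to the relatively independent square of $\mu$ over $Y$, this shows that $\pi$ is a measure-theoretic isomorphism. Since every orbit closure in $R_\pi$ carries an invariant measure, it also shows that $\pi$ is proximal.

\medskip

{\bf Step 3: The map $\pi$ is almost one-to-one.}

Suppose that every fiber has at least two points. Let $Y_0$ be the set of continuity points of $y\mapsto\pi^{-1}(y)$. Let $N\subseteq Y^\Z$ be the closure of the set of progressions $(T^{jn}y)_{j\in\Z}$, with $y\in Y$ and $n\in\Z$. Let $\mathcal P$ be the set of sequences $(x_j,x'_j)_{j\in\Z}$ in $M\times M$ such that
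$$x_j\neq x'_j\ \text{ and }\ \pi x_j=\pi x'_j\in Y_0\ \text{ for all }j,\qquad(\pi x_j)_{j\in\Z}\in N.$$
This is a nonempty $T$-invariant $G_\delta$ subset of $(M\times M)^\Z$, so it is a Baire space. Let $\Psi_1\colon\mathcal P\to\mathcal P$ be the left shift. Let $\Psi_2$ be the left shift followed by the exchange of the two points in position $0$.

\medskip

{\it Claim 2: Let $\xi\in\mathcal P$ and $i\in\{1,2\}$. If $\mathcal U$ and $\mathcal V$ are neighborhoods of $\xi$ and $\Psi_i\xi$ in $\mathcal P$, then $T^l\mathcal U$ meets $\mathcal V$ for some $l\in\Z$.}

Let $(\eta_j)\in N$ be the projection of $\xi$. We may assume that $\mathcal U$ and $\mathcal V$ are defined by open boxes $U_j\times U'_j$ and $V_j\times V'_j$ in the positions $|j|\leq L$, with $U_j\cap U'_j=\emptyset$. From now on $j$ ranges over these positions. Since all the points $\eta_j$ lie in $Y_0$, we can shrink $U'_j$ and $V_j$ so that
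\begin{equation}\label{eq:shadow}
\pi(U'_j)\subseteq\pi(U_j),\qquad\pi(V_j)\subseteq\pi(V'_j).
\end{equation}
The sets $\pi(U'_j)$ and $\pi(V_j)$ are neighborhoods of $\eta_j$ and $\eta_{j+1}$ respectively.

We first find $n\in\Z$ such that
\begin{equation}\label{eq:n}
U'=\bigcap_jT^{-jn}U'_j\neq\emptyset\qquad\text{and}\qquad V=\bigcap_jT^{-jn}V_j\neq\emptyset.
\end{equation}
This is a saturation property of the kind proved in \cite{GHSWY}. In our setting it follows from Section \ref{sec:prog}, applied to $(M,\mu)$. The law under $\Lambda$ of $(\pi\omega_{je_0},\pi\omega_{e_1+je_0})_j$ is an invariant measure on the closure of
$$\{(T^{jn}y,T^{m+jn}y)_j:y\in Y,\ m,n\in\Z\}.$$
This closure is an orbit closure of a distal $\Z^3$-action. It is therefore minimal, and the measure has full support in it. Taking $m=n$, we see that it contains $(\eta_j,\eta_{j+1})_j$. Hence
\begin{equation}\label{eq:pos}
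\Lambda\{\omega:\pi\omega_{je_0}\in\pi(U'_j)\text{ and }\pi\omega_{e_1+je_0}\in\pi(V_j)\text{ for all }j\}>0.
\end{equation}
For an open set $O\subseteq M$, Step 2 gives $1_O=g\circ\pi$ almost everywhere for some $g\geq0$. Moreover $\pi(O)\subseteq\supp(g\,m_Y)$, because $\mu$ has full support. If the set
$$\{\omega:\omega_{je_0}\in U'_j\text{ and }\omega_{e_1+je_0}\in V_j\text{ for all }j\}$$
were $\Lambda$-null, then applying Corollary \ref{cor:closure} to each coordinate in turn would contradict \eqref{eq:pos}. So this set has positive measure, and \eqref{eq:Lambda} provides an $n$ satisfying \eqref{eq:n}.

Since $\pi$ is proximal, the orbit closure of a finite tuple of points from one fiber contains the diagonal. Thus some power of $T$ moves all these points into any given nonempty open set. By compactness, there is a finite set $K\subseteq\Z$ such that any $2L+1$ points from one fiber are moved into $U'$ by some $T^k$ with $k\in K$.

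Fix $y\in Y_0$. The set $K_y=\{k\in K:T^ky\in\pi(U')\}$ is nonempty. We make four successive choices.
\begin{itemize}
\item For each $k\in K_y$ and each $j$, use \eqref{eq:shadow} to choose $u_{k,j}\in\pi^{-1}(y)$ with $T^{k+jn}u_{k,j}\in U_j$.
\item Choose $m$ such that all the points $T^mu_{k,j}$ lie in $V$. Then $T^{m+jn}u_{k,j}\in V_j$.
\item For each $j$, use \eqref{eq:shadow} to choose $z_j\in\pi^{-1}(y)$ with $T^{m+jn}z_j\in V'_j$.
\item Choose $k\in K$ such that all the points $T^kz_j$ lie in $U'$. Then $k\in K_y$.
\end{itemize}
For this $k$, the pair $T^{k+jn}(u_{k,j},z_j)$ belongs to $U_j\times U'_j$ and lies over $T^{k+jn}y$. Adding arbitrary pairs of distinct points over $T^{k+jn}y$ for $|j|>L$, we obtain a point of $\mathcal U$. Its image under $T^{m-k}$ lies in $\mathcal V$. This proves the claim.

\medskip

By Claim 2 and the continuity of $\Psi_i$, for every $\varepsilon>0$ the open set
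$$\{\xi\in\mathcal P:\dist(T^l\xi,\Psi_i\xi)<\varepsilon\text{ for some }l\in\Z\}$$
is dense in $\mathcal P$. By Baire's theorem, there are $\xi=(x_j,x'_j)_{j\in\Z}\in\mathcal P$ and $p,q\in E(X)$ with $p\xi=\Psi_1\xi$ and $q\xi=\Psi_2\xi$. Both elements act by $x_j\mapsto x_{j+1}$ and $x'_j\mapsto x'_{j+1}$, except that $qx_0=x'_1$ and $qx'_0=x_1$.

For $0\leq j<L$, a word $w_{L-1}\cdots w_0$ therefore sends $x_{-j}$ to $x_{L-j}$ if $w_j=p$, and to $x'_{L-j}$ if $w_j=q$. By Lemma \ref{lem:free}, the elements $p,q$ generate a free subsemigroup of rank two. This contradiction completes the proof of Theorem \ref{thm:main}. \qed

\section{Identities of enveloping semigroups}

In this section we prove Theorem \ref{thm:step}, Corollary \ref{cor:distal} and Theorem \ref{thm:eberlein}. The main point is the following proposition. In its proof, progressions are replaced by polynomial maps, in the sense of \cite{Lei3}, defined on a free group. The verification of minimality is in the spirit of the arguments for progressions in \cite{Zie} and \cite{BHK}.

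\begin{prop}\label{prop:freenil}
Let $c\geq2$, and let $(X,T)$ be a minimal nilsystem that is not of order $c-1$. Let $F$ be the free group on $x_1,\dots,x_r$. There is a homomorphism $F\to E(X)$ whose kernel is contained in $F_{c+1}$.
\end{prop}

\begin{proof}
{\bf Step 1: An affine description.} Write $X=G/\Gamma$, with $T$ the translation by $\tau$. By the standard reductions for minimal nilsystems \cite{HK18}, we may assume that the identity component $N$ of $G$ is simply connected and that $G$ is generated by $N$ and $\tau$. Put $\Gamma_0=\Gamma\cap N$. The set $X_0=N/\Gamma_0$ is a connected component of $X$. If $t$ is the number of components, then $T^t$ is minimal on $X_0$.

Write $\tau^t=b\gamma$ with $b\in N$ and $\gamma\in\Gamma$, and let $\alpha$ be conjugation by $\gamma$. Then $T^t(g\Gamma_0)=b\alpha(g)\Gamma_0$. On the Lie algebra $\fn$ of $N$, the map $D=\log\alpha$ is a rational nilpotent derivation. Define
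$$\fn_1=\fn,\qquad\fn_{k+1}=[\fn,\fn_k]+D\fn_k.$$
For $k\geq2$, these are the terms of the lower central series of the nilpotent Lie algebra $\fn\rtimes\R D$. They are rational, they vanish for large $k$, and $[\fn_j,\fn_k]\subseteq\fn_{j+k}$.

The operator $\Ad(\tau)^t=\Ad(b)\alpha$ acts trivially on each $\fn_k/\fn_{k+1}$. As $\Ad(\tau)$ is unipotent, taking logarithms shows that the same is true of $\Ad(\tau)$. Hence $G_k\subseteq\exp\fn_k$ for $k\geq2$. Since $X$ is not of order $c-1$, we conclude that $\fn_c\neq0$. Finally, Theorem \ref{thm:nil}(2) gives:
\begin{itemize}
\item[($*$)] a rational linear form on $\fn$ that vanishes on $\fn_2$ and takes a rational value at $\log b$ is zero.
\end{itemize}

\medskip

{\bf Step 2: Polynomial maps on $F$.} The Magnus expansion $x_i\mapsto1+X_i$ associates to each $s\in F$ an integer power series in noncommuting variables. Let $\mathcal V_k$ be the real span of the coefficients of the monomials of degree at most $k$, viewed as functions on $F$. It is finite dimensional, and $\mathcal V_0$ consists of the constants. We use the following classical facts \cite{CFL,MKS}:
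\begin{itemize}
\item $\mathcal V_j\mathcal V_k\subseteq\mathcal V_{j+k}$;
\item if $\varphi\in\mathcal V_k$ with $k\geq1$, then $s\mapsto\varphi(x_is)-\varphi(s)$ belongs to $\mathcal V_{k-1}$;
\item if $w\notin F_{c+1}$, then $\varphi(w)\neq\varphi(1)$ for some $\varphi\in\mathcal V_c$.
\end{itemize}
Consider the finite dimensional spaces of maps $F\to\fn$ given by
$$\fp=\sum_{k\geq1}\mathcal V_k\otimes\fn_k,\qquad\fh=\sum_{k\geq1}\mathcal V_{k-1}\otimes\fn_k.$$
With pointwise operations, $\fp$ is a nilpotent Lie algebra, $\fh$ is an ideal containing the constants, and $D\fp\subseteq\fh$. Let $P=\exp\fp$ and $H=\exp\fh$ be the corresponding groups of maps $F\to N$. For $g\in P$, the map $s\mapsto g(x_is)$ belongs to $gH$, because its logarithm differs from $\log g$ by an element of $\fh$. Likewise $\alpha(g)\in gH$, and hence
$$b_g=g^{-1}b\,\alpha(g)\in H.$$

Let $S\subseteq F$ be a finite set so large that restriction to $S$ is injective on $\fp$. Then $H$ is identified with a rational subgroup of $N^S$, so $\Delta=H\cap\Gamma_0^S$ is a lattice in $H$. The resulting rational structure on $\fh$ is spanned by tensors of Magnus coefficients with rational vectors, and does not depend on $S$. The map $h\Delta\mapsto(g(s)h(s)\Gamma_0)_{s\in S}$ intertwines
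\begin{equation}\label{eq:affine}
h\Delta\longmapsto b_g\alpha(h)\Delta
\end{equation}
with the diagonal action of $T^t$ on $X_0^S$.

\medskip

{\bf Step 3: For almost every $g\in P$, the map \eqref{eq:affine} is minimal.} Let $\ell$ be a rational linear form on $\fh$ vanishing on $[\fh,\fh]+D\fh$. The function $\ell(\log b_g)$ is a polynomial in $\log g$, and there are only countably many such forms $\ell$. By Theorem \ref{thm:nil}(2), it suffices to show that if this polynomial is a rational constant, then $\ell=0$.

Taking $g=1$ and using ($*$), we see that $\ell$ vanishes on the constants. Next, for $\zeta\in\fp$ we have
$$b_{\exp(\varepsilon\zeta)}=\exp(-\varepsilon\zeta)\exp(\varepsilon\Ad(b)\alpha\zeta)\,b.$$
Since $\ell\circ\log$ is a homomorphism on $H$, differentiating at $\varepsilon=0$ gives $\ell(\Ad(b)\alpha\zeta-\zeta)=0$.

Take $\zeta=\varphi\otimes\eta$, where $k\geq1$ and $\varphi\in\mathcal V_k$, $\eta\in\fn_k$ are rational. As $\varphi\otimes\fn_{k+1}\subseteq\fh$, we have $\varphi\otimes\fn_{k+2}\subseteq[\fh,\fh]+D\fh$. Moreover, $\Ad(b)\alpha\eta-\eta$ is congruent to $[\log b,\eta]+D\eta$ modulo $\fn_{k+2}$. Therefore
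$$\ell(\varphi\otimes[\log b,\eta])=-\ell(\varphi\otimes D\eta)\in\mathbb Q.$$
The rational form $\beta\mapsto\ell(\varphi\otimes[\beta,\eta])$ on $\fn$ vanishes on $\fn_2$, since $[\fn_2,\fn_k]\subseteq\fn_{k+2}$. By ($*$) it is zero, and then $\ell(\varphi\otimes D\eta)=0$ as well. Thus $\ell$ vanishes on $\mathcal V_k\otimes\fn_{k+1}$ for every $k\geq1$, and so $\ell=0$.

\medskip

{\bf Step 4: Conclusion.} For $w\notin F_{c+1}$ and $\gamma_0\in\Gamma_0$, the equation $g(w)=g(1)\gamma_0$ defines a proper algebraic subset of $P$. Indeed, if $\gamma_0\neq1$, it fails at $g=1$. If $\gamma_0=1$, it fails at $g=\exp(\varphi\otimes\eta)$, where $0\neq\eta\in\fn_c$ and $\varphi\in\mathcal V_c$ separates $w$ from $1$. Choose $g$ outside these countably many sets and satisfying Step 3.

For every large finite set $S$, the orbit closure of $(g(s)\Gamma)_{s\in S}$ contains $(g(x_is)\Gamma)_{s\in S}$. By compactness, there are $p_1,\dots,p_r\in E(X)$ with $p_i\,g(s)\Gamma=g(x_is)\Gamma$ for all $s\in F$. For $w\notin F_{c+1}$, the element $w(p_1,\dots,p_r)$ sends $g(1)\Gamma$ to $g(w)\Gamma\neq g(1)\Gamma$. So $x_i\mapsto p_i$ defines the required homomorphism.
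\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:step}]
(1) The system $X$ is an inverse limit of nilsystems. By Theorem \ref{thm:rp}, one of them, say $X'$, is not of order $d$. Apply Proposition \ref{prop:freenil} to $X'$ with $c=d+1$, and lift the homomorphism through the surjection $E(X)\to E(X')$. The kernel of the lift is contained in $F_{d+2}$. It also contains $F_{d+2}$, by Theorem \ref{thm:donoso}.

(2) The conclusions of Theorem \ref{thm:main} hold for some integer $d'$. Let $M$ be a minimal set, and suppose that $Y=Z_{d'}(M)$ is not of order $d$. By (1), for some $c\geq d+1$ the group $E(Y)$ contains the free $c$-step nilpotent groups of all finite ranks. It is a quotient of $E(X)$, so it satisfies the given identity. Then the identity holds in all $(d+1)$-step nilpotent groups, contrary to the hypothesis.

Thus $Y$ is of order $d$, and it is a factor of $Z_d(M)$. The map $Z_d(M)\to Y$ is proximal and $Z_d(M)$ is distal, so $Y=Z_d(M)$.
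\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:distal}]
A distal system is the union of its minimal subsets $M$, so $E(X)$ embeds in the product of the groups $E(M)$. If they are all of order $d$, then $E(X)$ is $d$-step nilpotent by Theorem \ref{thm:donoso}.

An almost one-to-one factor map defined on a minimal distal system is injective. Hence, if $E(X)$ has no free subsemigroup of rank two, Theorem \ref{thm:main} shows that all the $M$ are of order $d$ for some $d$. If $E(X)$ is $d$-step nilpotent, the same conclusion with this $d$ follows from Theorem \ref{thm:step}(2), applied to the identity $u_d=v_d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:eberlein}]
Let $e,e'$ be idempotents of $E(X)$. If $ee'=e$ and $e'e=e'$, then a word in $e,e'$ equals its first letter. If $ee'=e'$ and $e'e=e$, it equals its last letter. In either case, a suitable substitution in the identity gives $e=e'$. It follows that $E(X)$ has only one minimal left ideal $\mathcal M$, and that $\mathcal M$ has only one idempotent $e$. So $\mathcal M$ is a group.

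Let $x\in X$. For every $p\in E(X)$, the set $\mathcal Mp$ is a minimal left ideal, so $\mathcal Mpx=\mathcal Mx$. Hence $M=\mathcal Mx$ is the only minimal subset of the orbit closure of $x$. By Theorem \ref{thm:step}(2), this orbit closure is uniquely ergodic and $M$ is an almost one-to-one extension of $Z_d(M)$. The idempotent $e$ fixes every point of $M$, so each $p\in E(X)$ acts on $M$ as the element $pe$ of the group $\mathcal M$. Thus $M$ is distal, and $M=Z_d(M)$.

Put $y=ex$. The system $X\times X$ has the same enveloping semigroup as $X$. By what we have just proved, the orbit closure of $(x,y)$ has a unique invariant measure, and this measure is carried by $\mathcal M(x,y)$. This set lies in the diagonal, since $pe=p$ for $p\in\mathcal M$. Ergodic averages of continuous functions converge uniformly in a uniquely ergodic system. Applying this to the function $\dist$ completes the proof.
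\end{proof}

\section{Proof of Theorem \ref{thm:centralizer}}

We realize the given system as an ergodic measure $\mu$ on a topological system $(X,T)$. A {\it self-joining} is an invariant measure $\rho$ on $X^I$, with $I$ countable, whose one dimensional marginals all equal $\mu$. A {\it partial symmetry} of $\rho$ is a bijection $\theta\colon I_1\to I_2$ between subsets of $I$ such that $(x_i)_{i\in I_1}$ and $(x_{\theta i})_{i\in I_1}$ have the same law. We need the following standard back-and-forth construction.

\begin{lem}\label{lem:extend}
Let $\theta_1,\theta_2$ be partial symmetries of an ergodic self-joining $\rho$ on $X^I$. Then $\rho$ extends to an ergodic self-joining on $X^{I'}$, with $I'\supseteq I$, that is invariant under two permutations of $I'$ extending $\theta_1$ and $\theta_2$.
\end{lem}

\begin{proof}
Let $\theta\colon I_1\to I_2$ be a partial symmetry. Take two copies of $\rho$, with coordinates $x_i$ and $\tilde x_i$. Join them relatively independently over the identification $\tilde x_i=x_{\theta i}$ for $i\in I_1$. Almost every ergodic component has both marginals equal to $\rho$ and respects this identification. Such a component is an ergodic self-joining extending $\rho$, and in it $\theta$ extends to a partial symmetry defined on all of $I$.

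Apply this construction cyclically, infinitely often, to the current extensions of $\theta_1$, $\theta_1^{-1}$, $\theta_2$ and $\theta_2^{-1}$. The inverse limit of the resulting self-joinings is ergodic and has the required property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:centralizer}]
If $X$ is a system of order $d$, then the support of an ergodic self-joining is an orbit closure in $X^I$, and hence a system of order $d$. Its centralizer is $d$-step nilpotent by Theorem \ref{thm:hk}(4).

Conversely, suppose that $(X,\mu,T)$ is not isomorphic to a system of order $d$. Then there is a bounded function $f\neq0$ with $\E(f|Z_d(\mu))=0$. Apply Section \ref{sec:prog} to $(X,\mu)$, and let $\rho$ be the law of $(x_j)_{0\leq j\leq d}=(\omega_{je_0})_{0\leq j\leq d}$ under a typical ergodic component of $\Lambda$. This is an ergodic self-joining. Use Lemmas \ref{lem:shift} and \ref{lem:seminorm}(1) with test functions from a countable dense subset of $C(X)$. They show that $j\mapsto j+1$, for $0\leq j<d$, is a partial symmetry of $\rho$, and that
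$$\E_\rho(f(x_0)\,|\,x_1,\dots,x_d)=0.$$

In particular, $x_0$ is not a function of $x_1,\dots,x_d$. Consider the relatively independent square of $\rho$ over these $d$ coordinates. A suitable ergodic component of it is a self-joining with one additional coordinate $x_*$, such that $x_*\neq x_0$ almost surely and both $(x_0,x_1,\dots,x_d)$ and $(x_*,x_1,\dots,x_d)$ have law $\rho$. By Lemma \ref{lem:extend}, it extends to an ergodic self-joining that is invariant under permutations $r$ and $s_0$ with
$$r(j)=j+1\ \ (0\leq j<d),\qquad s_0(0)=*,\qquad s_0(j)=j\ \ (1\leq j\leq d).$$

Define $s_{k+1}=s_kr^{-1}s_k^{-1}r$. Suppose that $k<d$, that $s_k(0)=*$, and that $s_k$ fixes $1,\dots,d-k$. Then $r^{-1}s_k^{-1}r$ fixes $0,\dots,d-k-1$. So $s_{k+1}(0)=*$, and $s_{k+1}$ fixes $1,\dots,d-k-1$. By induction, $s_d(0)=*$. The permutation $s_d$ induces an element of the $(d+1)$-th term of the lower central series of the centralizer. This element is nontrivial, because $x_*\neq x_0$.
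\end{proof}

\section{Some further comments}

We close with three examples showing the limits of Theorem \ref{thm:main}.

The almost one-to-one extension cannot be removed. Let $X$ be a Sturmian subshift and let $\pi$ be its factor map onto a circle rotation. Points in the same fiber are asymptotic in both directions, so every $p\in E(X)$ that is not a power of $T$ is constant on fibers. The points $qpx$ and $pqx$ always lie in the same fiber, and the powers of $T$ are central. Hence $E(X)$ satisfies $pqp=ppq$, although $X$ is not distal. This also shows that the condition on the first letters in Theorem \ref{thm:eberlein} is needed.

Free subsemigroups cannot be replaced by free subgroups. The enveloping semigroup of a circle extension of a rotation is a metabelian group, because its elements acting trivially on the base rotate each fiber. Furstenberg's minimal skew product that is not uniquely ergodic \cite{Fur61} is a system of this kind.

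For distal systems the two cases of Theorem \ref{thm:main} exclude each other, but in general they do not. Let $X\subseteq\{0,1\}^\Z$ consist of the sequences in which every block of length $n$ has at most $\sqrt n$ ones. Its only invariant measure is a point mass. However, $X$ is topologically mixing, so some point of $X^\N$ has a dense orbit. Every self-map of the infinite set of coordinates of this point is then induced by an element of $E(X)$, and so $E(X)$ contains free subsemigroups of rank two.

For minimal systems, Theorem \ref{thm:main} reduces the classification of the systems whose enveloping semigroup satisfies an identity to the following problem.

\begin{ques}
Which almost one-to-one extensions of systems of order $d$ have an enveloping semigroup that satisfies an identity?
\end{ques}

\end{document}
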